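\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\title[Completeness of the Weil--Petersson metric]{%
  Completeness of the Weil--Petersson metric\\
  for degenerations with several parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Lem}{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{Prop*}{Proposition}
\newtheorem*{NOT}{Nilpotent Orbit Theorem}
\newtheorem*{Question*}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
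\begin{document}\begin{abstract}
 We prove Wang's conjecture that a boundary point of a variation of Hodge
 structure of Calabi--Yau type, with any number of parameters, is at finite
 Weil--Petersson distance exactly when all the monodromy logarithms
 annihilate the limit of the top Hodge line. We compare the metric
 pointwise with one single-valued holomorphic period. This also gives upper
 and lower bounds for the distance, with optimal constants. As an
 application, we show that the Weil--Petersson completion is a normal
 quasi-projective variety whenever the Hodge bundle is semiample.
\end{abstract}
\maketitle

\section*{Introduction}
Our starting point is Schmid's description of periods near a puncture. Write
\[
  \Delta:=\{|z|<1\},\qquad \Delta^*:=\Delta\setminus\{0\},\qquad
  \HH:=\{\Im t>0\},
\]
and consider a real polarized variation of Hodge structure of weight $n$ on
$(\Delta^*)^r\times\Delta^s$ with unipotent monodromy. On the universal
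cover, with coordinates $(t,w)$ and $z_j=e^{2\pi it_j}$, it is a family
$\Phi(t,w)$ of filtrations $V=\Phi^0\supset\dots\supset\Phi^{n+1}=0$ of a
complex vector space $V$ with a real structure and a polarization $Q$. The
translation $t_j\mapsto t_j+1$ acts on $\Phi$ by $e^{N_j}$, where
$N_1,\dots,N_r$ are commuting real nilpotent operators. We put
$y_j:=\Im t_j$ and $N(t):=\sum t_jN_j$.

\begin{NOT}[{\cite[(4.12)]{S}, \cite[\S1]{CKS}}]
 The family of filtrations $\Psi(z,w):=e^{-N(t)}\Phi(t,w)$ extends
 holomorphically to $\Delta^{r+s}$.
\end{NOT}

We assume throughout that the variation is of \emph{Calabi--Yau type}, that
is, $\dim\Phi^n=1$. Let $a(z,w)$ be a holomorphic generator of $\Psi^n$, and
set
\[
   a_0:=a(0),\qquad \Omega:=e^{N(t)}a,\qquad h(u,v):=i^nQ(u,\bar v).
\]
The Hodge decomposition is orthogonal for the indefinite Hermitian form $h$.
If $v^{(p)}$ denotes the component of $v$ of type $(n-p,p)$, the Hodge norm
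is given by $\|v^{(p)}\|^2=(-1)^ph(v^{(p)},v^{(p)})$. The
\emph{Weil--Petersson metric} is the Levi form of $-\log h(\Omega,\Omega)$:
\begin{equation}\label{eq:WP}
  ds^2(\xi)
  =\frac{|h(\partial_\xi\Omega,\Omega)|^2
     -h(\partial_\xi\Omega,\partial_\xi\Omega)\,h(\Omega,\Omega)}
     {h(\Omega,\Omega)^2}
  =\frac{\|(\partial_\xi\Omega)^{(1)}\|^2}{\|\Omega\|^2}.
\end{equation}
On a moduli space of Calabi--Yau manifolds this is the usual Weil--Petersson
metric, up to a constant factor \cite{T}. We allow it to degenerate.

\begin{Def}
 The origin is \emph{at infinite distance} if every piecewise $C^1$ path in
 $(\Delta^*)^r\times\Delta^s$ which tends to it has infinite length. The
 \emph{order} of the origin is the largest integer $k$ such that
 $(N_1+\dots+N_r)^ka_0\ne0$.
\end{Def}

Wang \cite{W1} showed for one parameter that the origin is at infinite
distance if and only if $N_1a_0\ne0$, and he conjectured the same criterion
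for several parameters (see \cite{W2,L,GLP}). We prove it in the following
form.

\begin{ThmA}
 The origin is at infinite distance if and only if $N_ja_0\ne0$ for some
 $j$. In that case the order $k$ is positive, and for each $\epsilon>0$ there
 are a closed polydisk $U$ centered at the origin and a constant $C$ such
 that
 \begin{equation}\label{eq:main}
   \Bigl(\frac1{\sqrt k}-\epsilon\Bigr)\log\|\Omega\|-C
   \le \dist_U(p_0,\cdot)\le(1+\epsilon)\log\|\Omega\|+C
 \end{equation}
 on $U^*:=U\setminus\{z_1\cdots z_r=0\}$. Here $\dist_U$ is the infimum of
 the lengths of paths in $U^*$, and $p_0\in U^*$ is a base point. Neither
 $1/\sqrt k$ nor $1$ can be improved.
\end{ThmA}

The `only if' part is elementary and is contained in \cite{L}. For the `if'
part, the strongest earlier results that we know are those of Lee \cite{L}.
They give the criterion outside a set of codimension two. For threefolds they
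also treat points on exactly two divisors, either along paths on which the
angles $\arg z_j$ are constant, or for the metric defined by the dominant
part of the potential.

There is a global consequence. Let $\bar S$ be a connected projective
manifold, $D\subset\bar S$ a simple normal crossing divisor, and suppose that
$S:=\bar S\setminus D$ carries a variation of Calabi--Yau type with unipotent
local monodromy. The sections $a$ are the local frames of a line bundle $L$
on $\bar S$, the \emph{Hodge bundle}. Fix a smooth Hermitian metric $|\cdot|$
on $L$ and put $\rho:=\log(\|\Omega\|/|a|)$. Let $D_\infty\subset D$ be the
set of points of positive order. If $L$ is semiample, there are a morphism
$\phi\colon\bar S\to Y$ with connected fibers onto a normal projective
variety, an ample line bundle $M$ on $Y$ and an integer $b>0$ with
$L^b=\phi^*M$.

\begin{ThmB}
 Suppose that $L$ is semiample, and let $\dist$ be the Weil--Petersson
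 pseudo-distance on $S$. Then $\phi|_S$ extends to a homeomorphism from the
 metric completion of $(S,\dist)$ onto the normal quasi-projective variety
 $Y\setminus\phi(D_\infty)$. Moreover, for each $\epsilon>0$ there are
 $c,C>0$ such that
 \[
     c\rho-C\le\dist(p_0,\cdot)\le(1+\epsilon)\rho+C\qquad\text{on } S.
 \]
\end{ThmB}

Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} have shown that $L$ is
semiample for smooth projective families of Calabi--Yau manifolds. The
problem of giving the completion an algebraic structure goes back to Wang
\cite{W2}. Zhang \cite{Z} constructed a completion by Gromov--Hausdorff
limits, which is exhausted by quasi-projective varieties and whose new points
are at finite distance.

Our method has a parallel in the work of Umehara and Yamada \cite{UY} on the
completeness lemma of MacLane and Osserman. Their metrics are also built from
holomorphic data by an indefinite Hermitian form, and at a parabolic end they
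meet the same obstacle as we do, namely that $\arg z$ cannot be controlled
along an arbitrary path. They single out one single-valued holomorphic
object, bound the ratios of the other data to it, and obtain a pointwise
comparison which applies to all paths at once. We make a similar comparison in
Section~\ref{sec:comp}, with a monodromy invariant period as the holomorphic
object. The extension across the puncture, which they get from the
completeness lemma, is supplied here by the nilpotent orbit theorem. Theorems
A and B are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

\section{Comparison with a single-valued period}\label{sec:comp}
Put $F:=\Psi(0)$. We use four standard facts.
\begin{itemize}
\item[(H1)] (\cite[(6.16)]{S}, \cite{CK1}.) The weight filtration $W$ of
 $N(y)$, centered at $n$, is the same for all $y\in(0,\infty)^r$. The pair
 $(W,F)$ is a mixed Hodge structure, and $Q(\cdot,N(y)^l\cdot)$ polarizes the
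 primitive part of $\Gr^W_{n+l}$. Deligne's bigrading
 $V=\bigoplus_{0\le p,q\le n}I^{p,q}$ splits $F$ and $W$, and
 $N_jI^{p,q}\subset I^{p-1,q-1}$. If $p+q=n+l$ with $l\ge0$, then $N(y)^l$
 maps $I^{p,q}$ isomorphically onto $I^{p-l,q-l}$.
\item[(H2)] (\cite[(2.20), (3.12)]{CKS}.) There is a real $Q$-skew operator
 $\delta$, commuting with the $N_j$ and strictly lowering both indices of
 $I^{p,q}$, such that $\hat I^{p,q}:=e^{-i\delta}I^{p,q}$ is the complex
 conjugate of $\hat I^{q,p}$. The form $Q$ pairs $\hat I^{p,q}$ only with
 $\hat I^{n-p,n-q}$. With $\hat F:=e^{-i\delta}F$, the family
 $\hat\Phi(t):=e^{N(t)}\hat F$ is a polarized variation on all of $\HH^r$.
\item[(H3)] (\cite[(2.5), (2.6)]{CK2}.) Near the origin $\Psi=A(z,w)F$, where
 $A$ is a holomorphic function with values in the automorphisms of $(V,Q)$,
 $A(0)=1$, and $A$ commutes with $N_j$ on $\{z_j=0\}$.
\item[(H4)] (\cite[(3.17)]{S}.) Period maps on $\HH$ are Lipschitz for the
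 Poincar\'e metric. Hence the Hodge norm $\|\cdot\|_t$ of $\hat\Phi(t)$, on
 $V$ or on $\End V$, satisfies
 $\bigl|d\log\|v\|_t\bigr|\le C\sum|dt_j|/y_j$ for each constant $v\ne0$.
\end{itemize}
We call $\hat\Phi$ the \emph{model}. Changing the generator $a$ changes
$\log\|\Omega\|$ by a bounded function, so in this section and the next we
take $a=Aa_0$.

Since $\dim F^n=1$, we have $F^n=I^{n,q}$ for a single $q$. By (H1), $q$ is
the order $k$, every product of $k+1$ of the $N_j$ annihilates $a_0$, and
$I^{n-k,0}$ is the line spanned by
\[
     \gamma:=(N_1+\dots+N_r)^ka_0 .
\]
In particular, $k=0$ if and only if all $N_ja_0$ vanish. The vector $\gamma$
is annihilated by $\delta$ and by all $N_j$. Therefore the period
$h(\Omega,\gamma)=h(a,\gamma)$ is single-valued and holomorphic on a full
neighborhood of the origin. Set
\[
  \hat a:=e^{-i\delta}a_0,\qquad \hat\Omega:=e^{N(t)}\hat a,\qquad
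  P(y):=h(\hat\Omega,\hat\Omega)=h(e^{2iN(y)}\hat a,\hat a).
\]
By (H2), only the term of degree $k$ in the exponential contributes. Thus $P$
is a homogeneous polynomial of degree $k$, positive on $(0,\infty)^r$, and
\begin{equation}\label{eq:P}
   P(y)=\frac{2^k}{k!}\,\bigl|h(a_0,N(y)^ka_0)\bigr|.
\end{equation}
So $h(a_0,\gamma)\ne0$, and we may consider
\[
    \mu:=|h(\Omega,\gamma)|/\|\Omega\|=\|\gamma^{(0)}\|.
\]
Differentiating and using \eqref{eq:WP}, we get
\begin{equation}\label{eq:grad}
  \partial_\xi\log\mu^2
   =\frac{h\bigl((\partial_\xi\Omega)^{(1)},\gamma^{(1)}\bigr)}
         {h(\Omega,\gamma)},\qquad\text{and hence}\qquad
  |d\log\mu|\le\frac{\|\gamma^{(1)}\|}{\|\gamma^{(0)}\|}\,ds .
\end{equation}
For threefolds this is a familiar identity of special geometry. It is used in
\cite{GV,BGH} to relate decay rates to charge-to-mass ratios in asymptotic
regimes. What we need is a bound for the last ratio on a whole neighborhood
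of the origin.

\begin{Prop*}
 As $(z,w)\to0$ in any manner, we have
 \[
    \frac{\|\Omega\|^2}{P(y)}\to1,\qquad
    \frac{\|\gamma^{(1)}\|^2}{\|\gamma^{(0)}\|^2}\to k,\qquad
    ds^2(\xi_J)-d\hat s^2(\xi_J)\to0 ,
 \]
 where $d\hat s^2$ is the Weil--Petersson metric of the model and
 $\xi_J:=\sum_{j\in J}y_j\,\partial/\partial t_j$ for
 $J\subset\{1,\dots,r\}$. In particular, for each $\epsilon>0$,
 \begin{equation}\label{eq:key}
     |d\log\mu|\le(\sqrt k+\epsilon)\,ds
 \end{equation}
 holds near the origin.
\end{Prop*}

The proof uses two lemmas. The second is in the spirit of the norm estimates
of \cite[\S5]{CKS}.

\begin{Lem}\label{lem:model}
 The model has the following properties.
 \begin{enumerate}
  \item[(i)] $y_j\|N_j\|_t\le C$.
  \item[(ii)] If $B\in\End V$ commutes with $N_j$, then $\|B\|_t$ is
    non-increasing in $y_j$.
  \item[(iii)] $\|\gamma\|_t\le C\|\gamma^{(0)}\|_t$ and
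    $\|\gamma^{(1)}\|_t^2=k\|\gamma^{(0)}\|_t^2$, where the components are
    taken with respect to $\hat\Phi(t)$.
 \end{enumerate}
\end{Lem}

\begin{proof}
 (i) For real $\lambda$, replacing $t_j$ by $t_j+\lambda$ replaces $\|v\|_t$
 by $\|e^{-\lambda N_j}v\|_t$. By (H4), $\|e^{\lambda N_j}\|_t\le C$ for
 $|\lambda|\le y_j$. Since $e^{\lambda N_j}$ is a polynomial in $\lambda$ of
 degree at most $n$, this bounds its coefficients.

 (ii) Let $\theta$ be the Higgs field of $\End V$ in the direction $t_j$, and
 let $\nabla'+\nabla''$ be the metric connection of the Hodge bundles.
 Flatness of $B$ means that $\nabla'B=-\theta B$ and $\nabla''B=-\theta^*B$.
 As $\theta$ is holomorphic,
 \[
   \partial\|B\|^2=-2\langle\theta B,B\rangle,\qquad
   \partial\bar\partial\|B\|^2=2\|\theta B\|^2+2\|\theta^*B\|^2 .
 \]
 By the Cauchy--Schwarz inequality, $\log\|B\|_t$ is subharmonic in $t_j$. It
 does not depend on $\Re t_j$, so it is convex in $y_j$. It is $O(\log y_j)$
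 as $y_j\to\infty$ by (H4), so it is non-increasing.

 (iii) For $k=0$ we have $\gamma=\hat\Omega$, so let $k\ge1$. We may take
 $t=iy$. Write $N=N(y)$. The vector $N^k\hat\Omega=N^ka_0$ is a non-zero
 multiple of $\gamma$. Its norm is at most $C\|\hat\Omega\|_t$ by (i), and
 its component of type $(n,0)$ has norm $2^{-k}k!\,\|\hat\Omega\|_t$ by
 \eqref{eq:P}. This is the first claim.

 Let $E_p$ be the span of $\hat a,N\hat a,\dots,N^p\hat a$, for
 $0\le p\le k$. Then $e^{iN}E_p\subset\hat\Phi^{n-p}$. The conjugate of
 $E_{k-p}$ lies in $\hat F^p$, so $e^{-iN}E_{k-p}$ is $h$-orthogonal to
 $\hat\Phi^{n-p+1}$. These two subspaces of the $(k+1)$-dimensional space
 $E_k$ have dimensions $p+1$ and $k-p+1$. Thus they share a non-zero vector,
 which has type $(n-p,p)$. It follows that $E_k$ is the sum of $k+1$ lines of
 distinct Hodge types. In particular $\gamma^{(1)}$ and $(N\hat\Omega)^{(1)}$
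 lie on the same line, and the Cauchy--Schwarz inequality used in
 \eqref{eq:grad} is an equality along the complex line $t=\zeta y$. On this
 line $\mu^2$ is a constant multiple of $(\Im\zeta)^{-k}$, and so
 \[
    |\partial_\zeta\log\mu^2|^2=\frac{k^2}{4(\Im\zeta)^2},\qquad
    d\hat s^2(\partial_\zeta)=\frac{k}{4(\Im\zeta)^2}.
 \]
 The quotient of these is $\|\gamma^{(1)}\|_t^2/\|\gamma^{(0)}\|_t^2$.
\end{proof}

\begin{Lem}\label{lem:close}
 Put $g:=e^{N(t)}Ae^{i\delta}e^{-N(t)}$, so that $\Phi=g\hat\Phi$ and
 $\Omega=g\hat\Omega$. Then $\|g-1\|_t\to0$ and
 $y_j\|\partial g/\partial t_j\|_t\to0$ as $(z,w)\to0$.
\end{Lem}

\begin{proof}
 Conjugation by $e^{N(\Re t)}$ is an isometry from $\|\cdot\|_{iy}$ to
 $\|\cdot\|_t$, and $e^{\pm iN(y)}$ is bounded by Lemma~\ref{lem:model}(i).
 For the first claim it is therefore enough to show that $\|\delta\|_{iy}$
 and $\|A-1\|_{iy}$ tend to zero. We may assume $y_1\ge\dots\ge y_r\ge1$.

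 Let $T$ act on $\hat I^{p,q}$ as multiplication by $p+q-n$. For $\lambda>0$,
 the operator $\lambda^{T/2}$ is real, preserves $Q$, and maps $\hat\Phi(t)$
 to $\hat\Phi(t/\lambda)$. Write $\delta=\sum_{l\ge2}\delta_l$ with
 $[T,\delta_l]=-l\delta_l$. Each $\delta_l$ commutes with all $N_j$. Taking
 $\lambda=y_r$ and using Lemma~\ref{lem:model}(ii), we obtain
 \[
   \|\delta_l\|_{iy}=y_r^{-l/2}\|\delta_l\|_{iy/y_r}
   \le y_r^{-l/2}\|\delta_l\|_{(i,\dots,i)}\to0 .
 \]

 Next, $A-1=(A(0,w)-1)+\sum_jA_j$, where
 \[
   A_j:=A(0,\dots,0,z_j,z_{j+1},\dots,z_r,w)
        -A(0,\dots,0,0,z_{j+1},\dots,z_r,w).
 \]
 By (H3), the first term commutes with all $N_j$, so its norm is $O(|w|)$.
 The operator $A_j$ commutes with $N_1,\dots,N_{j-1}$, and its matrix entries
 are $O(|z_j|)$. By Lemma~\ref{lem:model}(ii) and (H4),
 \[
   \|A_j\|_{iy}\le\|A_j\|_{i(1,\dots,1,y_j,\dots,y_r)}
   \le Cy_j^{C}e^{-2\pi y_j}\to0 .
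 \]

 The second claim follows from the first by Cauchy's estimate on the disk of
 radius $y_j/2$ about $t_j$. On this disk the Hodge norms are uniformly
 equivalent, by (H4).
\end{proof}

\begin{proof}[Proof of Proposition]
 The real automorphisms of $(V,Q)$ act transitively on the polarized Hodge
 structures of a given type, and they respect Hodge norms. So we may move
 $\hat\Phi(t)$ to a fixed point, and Lemma~\ref{lem:close} shows that the
 Hodge projectors of $\Phi$ and $\hat\Phi$ differ by $o(1)$ in the norm
 $\|\cdot\|_t$. The first two limits now follow from $\Omega=g\hat\Omega$ and
 Lemma~\ref{lem:model}(iii). By Lemmas~\ref{lem:model}(i)
 and~\ref{lem:close},
 \[
   \|\partial_{\xi_J}\hat\Omega\|_t\le C\|\hat\Omega\|_t,\qquad
   \|\partial_{\xi_J}\Omega-\partial_{\xi_J}\hat\Omega\|_t
      =o(\|\hat\Omega\|_t).
 \]
 Substituting into the middle expression of \eqref{eq:WP} gives the third
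 limit. Finally, \eqref{eq:key} follows from \eqref{eq:grad}.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\subsection*{Finite case}
Suppose that $N_ja_0=0$ for all $j$. By (H3), $N_ja$ vanishes on $\{z_j=0\}$.
Hence, in the finite sum $\Omega=\sum_It^IN^Ia/I!$ over multi-indices, $N^Ia$
is divisible by each $z_j$ with $I_j>0$. On the branch where $|\Re t_j|\le1$,
it follows that
\begin{equation}\label{eq:conv}
   \Omega(t,w)\to a(0,w)\quad\text{as } z\to0,
   \quad\text{together with all $w$-derivatives},
\end{equation}
and that $\partial\Omega/\partial z_j=O(|\log|z_j||^n)$. Since
$h(\Omega,\Omega)$ has a positive limit at the origin, \eqref{eq:WP} yields
\begin{equation}\label{eq:finite}
   ds\le C\Bigl(\sum_j\bigl|\log|z_j|\bigr|^n|dz_j|+|dw|\Bigr)
\end{equation}
near the origin. Thus radial paths have finite length, and the diameter of
$U^*$ tends to zero as $U$ shrinks to the origin.

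\subsection*{Infinite case}
Suppose that $J_\infty:=\{j\,;\,N_ja_0\ne0\}$ is not empty, so that $k\ge1$.
Given $\epsilon>0$, let $U$ be a closed polydisk of radius $e^{-2\pi R}$,
$R\ge1$, so small that \eqref{eq:key} and
\[
   P/2\le\|\Omega\|^2\le2P,\qquad
   ds^2(\xi_J)\le d\hat s^2(\xi_J)+\epsilon\quad\text{for all } J
\]
hold on $U^*$, and that $h(a,\gamma)$ has no zero on $U$. Then
$-\log\mu=\log\|\Omega\|+O(1)$ on $U^*$. Integrating \eqref{eq:key} along an
arbitrary path gives the lower bound in \eqref{eq:main}.

By \eqref{eq:WP}, $\log P$ is concave on $(0,\infty)^r$. Since $P$ is a
positive polynomial there, it is non-decreasing in each variable. If
$j\in J_\infty$, then $P(1,\dots,y_j,\dots,1)$ is not constant. Otherwise
\eqref{eq:WP} would make $\hat\Omega$ an eigenvector of the nilpotent
operator $N_j$, and $N_ja_0$ would vanish. Consequently
\begin{equation}\label{eq:growth}
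    P(y)\ge c\max_{j\in J_\infty}y_j\qquad\text{on } U^*
\end{equation}
for some $c>0$. So $\|\Omega\|\to\infty$ at the origin, and the origin is at
infinite distance.

For the upper bound, fix a point of $U^*$. We reach it by a path on which
$\Re t$, $w$ and the $y_j$ with $j\notin J_\infty$ are constant, while
\[
   y_j(\lambda):=\min(y_j,Re^\lambda)\quad(j\in J_\infty),\qquad
   0\le\lambda\le\lambda_1:=\log\max_{j\in J_\infty}(y_j/R).
\]
Put $f(\lambda):=\log P(y(\lambda))$. The interval $[0,\lambda_1]$ splits
into at most $r$ pieces, on each of which the velocity is $i\xi_J$ for a
fixed $J$. On such a piece,
\[
   d\hat s^2(\xi_J)
    =-\frac14\sum_{j,l\in J}y_jy_l
       \frac{\partial^2\log P}{\partial y_j\partial y_l}
    =\frac{f'-f''}4 ,
\]
and $0\le f'\le k$ by monotonicity and Euler's identity. Since
$ds(\xi_J)\le\frac14+ds^2(\xi_J)$, the length of the path is at most
\[
   \Bigl(\frac14+\epsilon\Bigr)\lambda_1+\frac{f(\lambda_1)-f(0)}4+\frac{rk}4
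   \le\Bigl(\frac12+\epsilon\Bigr)\log P(y)+C .
\]
Here we used \eqref{eq:growth} and $f(0)\ge\log P(1,\dots,1)$.

The initial point of the path lies in the compact connected set
\[
    U_0:=\{(z,w)\in U\,;\,|z_j|=e^{-2\pi R}\text{ for all } j\in J_\infty\}.
\]
By (H3), all points of $U_0$ have order zero. So \eqref{eq:finite} holds
uniformly on $U_0\cap U^*$, and this set has finite diameter. This proves the
upper bound, with $2\epsilon$ in place of $\epsilon$.

To see that the constants are optimal, take the tensor product of $k$ copies
of the standard variation of weight one on $\HH$. Then
$ds^2=\sum|dt_j|^2/4y_j^2$, and up to bounded errors
\[
   \dist_U(p_0,\cdot)=\frac12\Bigl(\sum(\log y_j)^2\Bigr)^{1/2},\qquad
   \log\|\Omega\|=\frac12\sum\log y_j .
\]
Their ratio tends to $1/\sqrt k$ along the diagonal, and to $1$ when only
$y_1$ tends to infinity. \qed

\section{Proof of Theorem B}\label{sec:B}
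We apply the preceding sections at each point $q\in\bar S$, allowing $r=0$,
and write $k(q)$, $\gamma_q$ and $P_q$ for the resulting objects. The main
issue is that $\gamma_q$ depends on $q$, while a short path may pass through
many charts in directions in which $ds^2$ is small.

\subsection*{The potential on a stratum}
Let $D_j$ be the components of $D$. A \emph{stratum} is a connected component
of the set $D_J^\circ$ of points that lie on $D_j$ exactly for $j\in J$.
Consider a chart centered at $q$ which meets $D_J^\circ$, and put
$N_J:=\sum_{j\in J}N_j$. At a point $q'\in D_J^\circ$ of this chart, the
monodromy logarithms are the $N_j$ with $j\in J$, and the role of $a_0$ is
played by
\[
    \sigma(q'):=\exp\Bigl(\sum_{j\notin J}t_jN_j\Bigr)a(q').
\]
By (H3),
\begin{equation}\label{eq:order}
    N_J^l\sigma(q')=0\quad\text{if and only if}\quad N_J^la(q)=0 .
\end{equation}
Hence the order is constant on each stratum, and $D_\infty$ is a union of
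components of $D$. On a stratum of order $k$ we have
$\gamma_{q'}=N_J^k\sigma(q')$, and we define
\[
    u:=-\log|h(\sigma,N_J^k\sigma)| .
\]
By the Proposition and \eqref{eq:P},
\begin{equation}\label{eq:limit}
    e^{-u}=2^{-k}k!\lim_{\lambda\to\infty}\lambda^{-k}\|\Omega\|^2,
\end{equation}
where $y_j=\lambda$ for $j\in J$ and the other coordinates are fixed. The
limit is the same if $y_j=\lambda+O(1)$. So $u$ depends on the frame $a$ of
$L$ but not on the chart.

\begin{Lem}\label{lem:stratum}
 On a stratum of order $k$ the following hold.
 \begin{enumerate}
 \item[(i)] The function $u$ is plurisubharmonic. Its Levi form vanishes on
   $\xi$ if and only if $\partial_\xi(N_J^k\sigma)$ is a multiple of
   $N_J^k\sigma$, and the factor is then $-\partial_\xi u$.
 \item[(ii)] If $q$ is a boundary point of the stratum, then $k(q)\ge k$, and
   near $q$
   \[
      C^{-1}\bigl(\min_{j\notin J}y_j\bigr)^{k(q)-k}\le e^{-u}
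      \le C\bigl(\max_{j\notin J}y_j\bigr)^{n}.
   \]
 \end{enumerate}
\end{Lem}

\begin{proof}
 (i) Let $\beta(v,v')$ be the multiple of $h(v,N_J^kv')$, by a constant of
 modulus one, which is Hermitian and has $\beta(\sigma,\sigma)>0$. The vector
 $\eta:=\partial_\xi\sigma+(\partial_\xi u)\sigma$ is $\beta$-orthogonal to
 $\sigma$, and the Levi form equals $-\beta(\eta,\eta)/\beta(\sigma,\sigma)$.

 Consider the mixed Hodge structure at the point in question. We have
 $\eta\in F^{n-1}$ by transversality, and $N_J^{k+1}\eta=0$ because
 $N_J^{k+1}\sigma$ vanishes identically. Thus $\eta\in W_{n+k}$, and its
 class in $\Gr^W_{n+k}$ is primitive. This class lies in $F^{n-1}$ and is
 orthogonal to the part of type $(n,k)$, so it has type $(n-1,k+1)$. By (H1),
 $\beta(\eta,\eta)\le0$, with equality only if $\eta\in W_{n+k-1}$. In that
 case
 \[
    N_J^k\eta\in F^{n-k-1}\cap W_{n-k-1}=I^{n-k-1,0}\cong I^{n,k+1}=0 .
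 \]
 Conversely, if $N_J^k\eta$ is a multiple of $N_J^k\sigma$, then
 $\beta(\eta,\eta)$ is a multiple of $\beta(\eta,\sigma)=0$.

 (ii) Near $q$, the functions $\|\Omega\|^2$ and $P_q$ are comparable. By
 \eqref{eq:limit}, $e^{-u}$ is comparable to the limit of $\lambda^{-k}P_q$,
 where $y_j=\lambda\to\infty$ for $j\in J$. This limit is therefore finite
 and positive. It is a homogeneous polynomial of degree $k(q)-k$ in the
 remaining $y_j$, and it is non-decreasing in each of them.
\end{proof}

\subsection*{Periods near a fiber}
Let $x\in Y$, and let $\tau$ be a frame of $M$ near $x$. Near the fiber
$Z:=\phi^{-1}(x)$ we use only frames $a$ with $a^b=\phi^*\tau$. They are
unique up to roots of unity, so $\|\Omega\|$ and $u$ are single-valued.
Periods that are flat along such fibers also play a central role in
\cite{BFMT}.

\begin{Lem}\label{lem:fiber}
 The order is constant on $Z$, and $N_J^k\sigma$ is locally constant on
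 $Z\cap D_J^\circ$, where $k$ is this order. There are a neighborhood $B_x$
 of $x$ and a continuous function $\psi_x$ on $B_x$ such that
 $\psi_x\circ\phi$ is pluriharmonic,
 \begin{equation}\label{eq:psi}
    \psi_x\circ\phi=\log\left|\frac{h(a,\gamma_q)}{h(a(q),\gamma_q)}\right|
    \qquad\text{near each } q\in Z,
 \end{equation}
 and
 \begin{equation}\label{eq:lip}
    \bigl|d(\psi_x\circ\phi-\log\|\Omega\|)\bigr|\le(\sqrt n+1)\,ds
    \qquad\text{on } S\cap\phi^{-1}(B_x).
 \end{equation}
\end{Lem}

\begin{proof}
 Let $X$ be an irreducible component of some $Z\cap D_J^\circ$, and let $k$
 be the order of its points. By Lemma~\ref{lem:stratum}, $u$ is
 plurisubharmonic and bounded above on the regular part $X_{\rm reg}$. This
 is a Zariski open subset of a connected compact manifold, so $u$ is
 constant on $X$. Lemma~\ref{lem:stratum}(i) shows that $N_J^k\sigma$ is
 locally constant on $X$, and Lemma~\ref{lem:stratum}(ii) shows that
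 $k(q)=k$ for all $q\in\bar X$. The fiber $Z$ is connected and is covered by
 finitely many such $\bar X$. Hence the order is constant on $Z$.

 Let $q\in\bar X$. By \eqref{eq:order}, the vector $v:=N_J^ka(q)$ is not
 zero. It lies in $I^{n-k,0}$, so it is a multiple of $\gamma_q$ and is
 annihilated by all the monodromy logarithms at $q$. Each local branch of
 $\bar X$ at $q$ contains a holomorphic disk $\zeta\mapsto q(\zeta)$ with
 $q(0)=q$ and $q(\zeta)\in X_{\rm reg}$ for $\zeta\ne0$. Along a radius of
 this disk,
 \[
    N_J^k\sigma=\exp\Bigl(\sum_{j\notin J}t_jN_j\Bigr)\bigl(v+O(|\zeta|)\bigr)
    =v+O\bigl(|\zeta|\,|\log|\zeta||^n\bigr).
 \]
 So the locally constant vector $N_J^k\sigma$ equals $v$ on the whole branch.
 Thus $\gamma_{q'}=v$ for all $q'\in X$ near $q$. Moreover
 $|h(a(q'),v)|=e^{-u}$ is constant, and so equals $|h(a(q),v)|$.

 It follows that the right-hand side of \eqref{eq:psi} has the same germ at
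 $q'$ as the corresponding function for $q'$, for all $q'\in Z$ near $q$.
 Since $Z$ is compact, these germs define a pluriharmonic function on a
 neighborhood of $Z$. This neighborhood contains $\phi^{-1}(B_x)$ for some
 $B_x$. The function is constant on the fibers, which are compact and
 connected, so it descends to $B_x$. After shrinking $B_x$, we get
 \eqref{eq:lip} from \eqref{eq:key}.
\end{proof}

\subsection*{Short paths}
Fix a distance on $Y$ which defines its classical topology.

\begin{Lem}\label{lem:short}
 If $c_\nu$ are paths in $S$ whose lengths tend to zero, then the diameters
 of the sets $\phi(c_\nu)$ tend to zero.
\end{Lem}

\begin{proof}
 Call $\Lambda\subset Y$ a \emph{null continuum} if it has more than one
 point and is the Hausdorff limit of $\phi(c_\nu)$ for such a sequence. We
 must show that there is none. By passing to subarcs, one sees that each
 point of a null continuum $\Lambda$ lies in arbitrarily small null continua
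 contained in $\Lambda$.

 Suppose that one exists, and let $X$ be minimal among the Zariski closed
 subsets of $Y$ which contain one, say $\Lambda$. Then $\Lambda$ meets every
 dense Zariski open subset of $X$. By the previous observation, $X$ is
 irreducible, and its dimension is positive. Choose a locally closed
 irreducible subvariety $\tilde X$ of a stratum which is dominant and
 generically finite over $X$. Then choose a section $f$ of some power $M^l$
 such that $X':=X\cap\{f\ne0\}$ is non-empty and smooth, and
 $\tilde X':=\tilde X\cap\phi^{-1}(X')$ is a finite unramified cover of $X'$.

 We claim that $u|_{\tilde X'}$ is strictly plurisubharmonic on a non-empty
 Zariski open set. By Lemma~\ref{lem:stratum}(i), the Levi form degenerates
 exactly where the linear map
 $\xi\mapsto\partial_\xi(N_J^k\sigma)\wedge N_J^k\sigma$ is not injective. In
 a chart at a point of the closure of $\tilde X'$, this map is, up to an
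 invertible factor,
 \[
   \xi\longmapsto
   \Bigl(\partial_\xi+\sum_{j\notin J}\frac{dz_j(\xi)}{2\pi iz_j}N_j\Bigr)
   N_J^ka\wedge N_J^ka .
 \]
 It is meromorphic, so the degeneracy locus is algebraic by Chow's theorem.
 It remains to find one point outside this locus. Give $M$ a Fubini--Study
 metric $|\cdot|_M$, and let $\omega$ be the Levi form of $-\log|\tau|_M^2$.
 For $0<\epsilon<1/l$, the function
 \[
     bu+\bigl(\log|\tau|_M^2-\epsilon\log|f|_M^2\bigr)\circ\phi
 \]
 is independent of $\tau$, and so is defined on all of $\tilde X'$. The
 section $\phi^*f$ vanishes on the boundary of $\tilde X'$. By the
 \L ojasiewicz inequality, $y_j\le C(1+|\log|f|_M|)$ on $\tilde X'$ near a
 boundary point, for $j\notin J$. Lemma~\ref{lem:stratum}(ii) now shows that
 our function tends to $+\infty$ at the boundary. At its minimum, the Levi
 form of $bu$ is at least $(1-\epsilon l)\phi^*\omega>0$. This proves the
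 claim.

 Hence $\Lambda$ contains a point $x_*\in X'$ having a preimage at which
 $u|_{\tilde X'}$ is strictly plurisubharmonic. We identify $X$ near $x_*$
 with $\tilde X'$ near this preimage, and fix one frame $\tau$ near $x_*$.
 Embed a neighborhood of $x_*$ in $Y$ into a Euclidean space so that $X$
 becomes an open subset of a linear subspace. From now on, balls and
 diameters refer to this embedding. The kernel
 $K(x,x'):=h(\sigma(x),N_J^k\sigma(x'))$ is holomorphic in $x$ and
 antiholomorphic in $x'$. Calabi's diastasis \cite{C}
 \[
     \mathcal D(x,x'):=\log\left|\frac{K(x,x')K(x',x)}{K(x,x)K(x',x')}\right|
 \]
 equals the Levi form of $u$ on $x'-x$, up to $O(|x'-x|^3)$. So there is a
 ball $B$ about $x_*$ such that $K(x,x')\ne0$ and $\mathcal D(x,x')>0$ for
 distinct $x,x'\in X\cap B$.

 For $x\in X\cap B$, take $B_x$ in Lemma~\ref{lem:fiber} to be an open ball
 in $B$ with center $x$, and let $R(x)>0$ be its radius. By \eqref{eq:psi}
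 and analytic continuation on the convex set $X\cap B_x$,
 \[
     \psi_x(x')=\log|K(x',x)/K(x,x)|\qquad(x'\in X\cap B_x).
 \]
 Suppose that a null continuum $\Lambda'\subset X\cap B$ contains two
 distinct points $x,x'$ with $R(x),R(x')>\diam\Lambda'$. The approximating
 paths eventually lie over $B_x\cap B_{x'}$, where \eqref{eq:lip} gives
 \[
     \bigl|d\bigl((\psi_x-\psi_{x'})\circ\phi\bigr)\bigr|
     \le2(\sqrt n+1)\,ds .
 \]
 So $\psi_x-\psi_{x'}$ is constant on $\Lambda'$. Comparing its values at $x$
 and $x'$, we find $\mathcal D(x,x')=\psi_x(x')+\psi_{x'}(x)=0$, which is
 impossible.

 Thus each such $\Lambda'$ has at most one point with $R>\diam\Lambda'$. We
 can therefore choose null continua
 $\Lambda\cap B\supset\Lambda_1\supset\Lambda_2\supset\cdots$ with diameters
 tending to zero, such that $R\le\diam\Lambda_m$ on $\Lambda_{m+1}$. At their
 common point $R=0$, a contradiction.
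\end{proof}

\subsection*{The completion}
Put $S^\circ:=\bar S\setminus D_\infty$ and
$Y^\circ:=Y\setminus\phi(D_\infty)$. By Lemma~\ref{lem:fiber},
$S^\circ=\phi^{-1}(Y^\circ)$. By the Proposition, $\rho$ is locally bounded
near points of $S^\circ$ and tends to $+\infty$ at each point of $D_\infty$.

The upper bound in Theorem B follows by covering $\bar S$ with finitely many
polydisks from Section~\ref{sec:A}. For the lower bound, cover $Y$ by
finitely many open sets, each relatively compact in some $B_x$. Over each of
them, $\rho$ differs from $\log\|\Omega\|-\psi_x\circ\phi$ by a bounded
function. By Lemma~\ref{lem:short} there is an $\ell>0$ such that every path
of length at most $\ell$ lies over one of these sets. By \eqref{eq:lip},
$\rho$ changes by at most a fixed constant along such a path. Cutting an
arbitrary path into pieces of length at most $\ell$ gives
$\dist(p_0,\cdot)\ge c\rho-C$.

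By \eqref{eq:finite}, $\dist$ extends continuously to $S^\circ\times
S^\circ$. We show that it vanishes on a fiber $Z\subset S^\circ$. Here $k=0$,
so $\sigma$ is locally constant on $Z\cap D_J^\circ$ by
Lemma~\ref{lem:fiber}. In a chart centered at a regular point of this set,
let $(0,w(\lambda))$ be a smooth arc in it. Then $a(0,w(\lambda))$ is
constant. By \eqref{eq:conv} and \eqref{eq:WP}, the length of the arc
$(z,w(\lambda))$ in $S$ tends to zero as $z\to0$. So $\dist$ vanishes on the
regular part of each irreducible component of $Z\cap D_J^\circ$. By
continuity and the connectedness of $Z$, it vanishes on $Z$.

Since $\phi$ is proper, $\dist$ descends to a continuous pseudo-distance on
$Y^\circ$. By Lemma~\ref{lem:short}, it is a distance and defines the
topology of $Y^\circ$. By the lower bound, bounded sets stay away from
$\phi(D_\infty)$, so closed bounded sets are compact. Hence $Y^\circ$ is
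complete. As $\phi(S)$ is dense in $Y^\circ$, the proof is finished. \qed

\begin{Rem}
 Theorem B needs some hypothesis on $L$. On a Hilbert modular surface,
 consider the real variation of weight one defined by the first factor of
 $\HH\times\HH$. The lattice projects densely to that factor, so $\dist$
 vanishes identically. Yet the points over the cusps have order one, and
 $\rho$ is unbounded. Theorem A still applies near each of these points.
\end{Rem}

\begin{Rem}[The distance conjecture]
 Suppose that the variation is integral and that $k\ge1$. The space
 $\bigcap\ker N_j$ is defined over the rationals and contains $\gamma$. So it
 contains an integral vector $\gamma'$ with $h(a_0,\gamma')\ne0$. The mass
 $m:=|h(\Omega,\gamma')|/\|\Omega\|$ is comparable to $1/\|\Omega\|$, and
 Theorem A gives
 \[
    C^{-1}e^{-(\sqrt k+\epsilon)\dist_U(p_0,\cdot)}\le m
    \le Ce^{-(1-\epsilon)\dist_U(p_0,\cdot)}
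 \]
 on the whole of a small $U^*$. For threefolds, with the physical
 normalization $2\,ds^2$, the decay rate thus lies between $1/\sqrt2$ and
 $\sqrt{3/2}$. This is the exponential decay predicted by Ooguri and Vafa
 \cite{OV}, with the lower bound for the rate proposed in \cite{E}. We make
 no claim about the existence of stable states with these charges.
\end{Rem}

\begin{Rem}
 Theorem A does not determine the limiting behavior of the ratio of the
 distance to $\log\|\Omega\|$. Let $k_j$ be the largest integer with
 $(N_1+\dots+N_j)^{k_j}a_0\ne0$, and put $k_0=0$. The example at the end of
 Section~\ref{sec:A} suggests the following.
 \begin{Question*}
  If $k\ge1$, is $\dist_U(p_0,\cdot)$ asymptotic to
  $\frac12\bigl(\sum_j(k_j-k_{j-1})(\log y_j)^2\bigr)^{1/2}$ as $(z,w)\to0$
  in the region $y_1\ge\dots\ge y_r$?
 \end{Question*}
\end{Rem}

\end{document}
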